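# Directed Low-Diameter Decompositions Need Loss Ω(log n log log n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** A directed low-diameter decomposition (LDD) deletes each edge with probability at most $L/D$ times its length, so that every remaining strongly connected component has diameter at most $D$. Bringmann, Fischer, Haeupler and Latypov achieved loss $L=O(\log n\log\log n)$, which left a $\log\log n$ gap to the lower bound inherited from undirected graphs.

We close this gap: some directed graphs require loss $\Omega(\log n\log\log n)$. The bound comes from $n$-vertex directed graphs of girth $g$ in which every feedback vertex set has size $\Omega(\frac ng\log n\log\log n)$. Hence Seymour's 1995 theorem on fractional packings of directed cycles is tight, and the standard linear programs for Directed Feedback Vertex Set and Feedback Arc Set have integrality gap $\Theta(\log n\log\log n)$. It also follows that the Erdős–Pósa function of directed cycles is $\Omega(k\log k\log\log k)$, and so exceeds its undirected counterpart.

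## 1 Introduction

Many algorithms for directed graphs begin by deleting a few edges so that the strongly connected components become simple. In approximation algorithms for feedback problems the components should be single vertices [Sey95, ENSS98]. In shortest-path algorithms they should have small diameter [BGW20, BNW22]. The best known guarantee in both settings loses a factor $O(\log n\log\log n)$, and in both the $\log\log n$ goes back to a recursion of Seymour [Sey95].

There was reason to suspect that this factor is an artifact. The same recursion gave an $O(\log n\log\log n)$ bound for probabilistic tree embeddings [Bar98], which was later improved to $O(\log n)$ [FRT04]. We show that in directed graphs Seymour's recursion is optimal up to a constant factor.

### 1.1 Low-Diameter Decompositions

Undirected LDDs go back to Awerbuch [Awe85], and their optimal loss is $\Theta(\log n)$ [Bar96]. The directed version was formulated by Bernstein, Nanongkai and Wulff-Nilsen [BNW22] for their near-linear-time algorithm for negative-length shortest paths.

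**Definition (Directed LDD).** Let $G=(V,E,\ell)$ be a directed graph with positive edge lengths, and let $D\ge1$. An *LDD with loss $L$* is a random set $S\subseteq E$ such that:

- any two vertices $x,y$ in one strongly connected component of $G\setminus S$ satisfy $d_G(x,y)\le D$;
- every edge $e$ satisfies $\Pr(e\in S)\le L\cdot\ell(e)/D$.

**Quest 1: The Optimal Loss.** The loss in [BNW22] is $O(\log^2n)$. Bringmann, Fischer, Haeupler and Latypov [BFHL25] reduced it to $O(\log n\log\log n)$. Later work reached the same loss with faster algorithms [Li25, LMR25] and with stronger guarantees [HHWZ25], and obtained a bound independent of $n$ for graphs of bounded pathwidth [AF26]. Haeupler, Hladík, Wang and Zhang [HHWZ25] remark that the $\log\log n$ factor may be necessary. To our knowledge, the best published lower bound is $\Omega(\log n)$.

**Quest 2: Packing and Covering Cycles.** Let $\tau(G)$ be the minimum size of a feedback vertex set, and let $\tau^*(G)$ be its fractional relaxation. By duality, $\tau^*$ is also the maximum value of a fractional packing of directed cycles. Seymour [Sey95] proved that $\tau=O(\tau^*\log\tau^*\log\log\tau^*)$, and Even, Naor, Schieber and Sudan [ENSS98] developed this into approximation algorithms. The classical examples only have $\tau=\Omega(\tau^*\log\tau^*)$. For integral packings, Reed, Robertson, Seymour and Thomas [RRST96] proved that a directed graph without $k$ disjoint cycles has $\tau\le f(k)$. The lower bound $f(k)=\Omega(k\log k)$, due to Alon, has the same order as the tight bound for undirected graphs [EP65].

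**Side Quest: Weak versus Strong.** The definition above measures distances in $G$. Measuring them in $G\setminus S$ is more demanding, so our lower bound covers both variants.

## 2 Results and Technical Overview

Our first theorem matches the upper bound of [BFHL25].

**Theorem 1.** *For every sufficiently large $n$ there are an $n$-vertex directed graph with unit edge lengths and a parameter $D$ for which every LDD has loss $\Omega(\log n\log\log n)$.*

It follows from a statement about cycles. The *girth* is the length of a shortest directed cycle.

**Theorem 2.** *For every sufficiently large $n$ there is an $n$-vertex directed graph of finite girth $g$ with*
$$\tau=\Omega\Big(\frac ng\cdot\log n\log\log n\Big).$$

Giving each vertex weight $1/g$ shows that $\tau^*\le n/g$. So the worst-case ratio $\tau/\tau^*$ is $\Theta(\log n\log\log n)$. The proof of Theorem 1 gives the same conclusion for feedback arc sets.

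**Corollary 3.** *For every sufficiently large $k$ there is a directed graph with $\tau^*<k$, and thus without $k$ disjoint cycles, that has $\tau=\Omega(k\log k\log\log k)$.*

The rest of this section outlines the proof. Only the definitions and Theorem 4 are used later.

### 2.1 Large Girth via Tree Codes

A vertex of our graph stores a string of $R$ symbols with about $b=R^3$ bits each, so that $\log n=\Theta(bR)$. A *flip of type $j$* keeps the first $j$ symbols and changes the others pseudorandomly. If $i$ is the smallest type on a cycle, then restoring the next $s$ symbols takes $\Omega(bs)$ flips with types in $[i,i+s]$. This is a variant of the distance property of Schulman's tree codes [Sch96].

To turn flips into length, each vertex also stores $R$ counters, which we call *wallets*. One unit of length adds a coin to every wallet. A flip of type $j$ has length zero. It withdraws about $R/(j-k)$ coins from each wallet $k<j$, and it may set the other wallets freely. On the cycle above, wallet $i-1$ must therefore supply $\Omega(bR)$ coins per dyadic scale $s$. The girth is $\Omega(bR\log R)=\Omega(\log n\log\log n)$.

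The exact prices are dyadic. Let $R=2^T$ and write $[N]=\{0,\dots,N-1\}$. For $1\le j<R$, the *blocks of $j$* are the maximal dyadic intervals contained in $[j]$. The *price vector* $w^j\in\mathbb Z^{R}$ is
$$w^j_k=\begin{cases}R/|u|&\text{if $k$ lies in the block $u$ of $j$,}\\0&\text{if }k\ge j.\end{cases}$$

### 2.2 Large Feedback Sets via Entropy

Suppose that a cheap cut makes the graph acyclic. We split the topological order at medians, once for each type. When everything except the wallets is fixed, these splits define an object of the following kind.

**Definition (Hierarchy).** Let $\Omega=[M]^R$ with $M>R$. A *hierarchy* is a sequence $P=(P_0,\dots,P_R)$ of functions $\Omega\to\mathbb Z$ such that:

- $P_j(\psi)$ depends only on $\psi_0,\dots,\psi_{j-1}$;
- $P_j$ is non-increasing in every coordinate;
- $P_{j-1}(\psi)$ is determined by $P_j(\psi)$.

The level sets of $P_j$ are its *cells*. The *perimeter* is
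$$\operatorname{per}(P)=\sum_{k\in[R]}\Pr_\psi\big[\psi_k<M-1\text{ and }P_R(\psi)\ne P_R(\psi+e_k)\big].$$
A point $\psi$ is *$j$-safe* for $P$ if $\psi+w^j\in\Omega$ and $P_j(\psi+w^j)=P_j(\psi)$.

At a $j$-safe point one can save up for a flip of type $j$ without leaving the cell. We use such points to show that a flip barely changes the distribution of the cell. Flips form an expander, so the $j$-th median split must be decided by the wallets. Thus $P_R$ has entropy $\Omega(R)$. For $M=O(R)$ this forces perimeter $\Omega(1)$, and so the cut was not cheap.

### 2.3 The Overlap Theorem

The difficulty is that safe points can be rare. Cut every coordinate into pieces of length $R/\delta$. The perimeter is about $\delta$, but for typical $j$ a random point is $j$-safe only with probability $R^{-\Theta(\delta)}$. A union bound over the blocks of $j$ would lose the whole factor $\log R$ that the prices gained. Our main technical result avoids any such loss.

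**Theorem 4 (Overlap).** *For every $\gamma>0$ there is a constant $C_\gamma$, independent of $R$ and $M$, with the following property. To each hierarchy $P$ one can assign numbers $\varepsilon_1(P),\dots,\varepsilon_{R-1}(P)\ge0$ such that:*

1. *$\sum_j\varepsilon_j(P)\le C_\gamma R\,(\operatorname{per}(P)+R/M)$.*
2. *Let $P^0,P^1$ be hierarchies, and let $U^s$ be a union of cells of $P^s_j$ for $s\in\{0,1\}$. If*
$$\Pr[U^0]+\Pr[U^1]>1+\gamma+\varepsilon_j(P^0)+\varepsilon_j(P^1),$$
*then $U^0\cap U^1$ contains a point that is $j$-safe for both hierarchies.*

We prove this by moving a random point away from the cell boundaries, one block at a time. A piece of boundary hinders this in two ways. It can be revealed long after the coordinate it cuts, or it can lie close to other pieces. Each effect matters at one scale and decays geometrically at the others. Every other effect of the move is charged to a variance, and these variances telescope.

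## 3 Preliminaries

**Notation.** Logarithms have base 2. Vectors are compared coordinatewise. We write $\psi_{<j}$ for the entries of $\psi$ with index below $j$, and $\mathbf 1_v$ for the indicator vector of a set $v$ of coordinates. Probabilities are uniform unless stated otherwise.

**Intervals.** From now on an *interval* is a dyadic subinterval of $[R]$. The intervals form a binary tree. For an interval $v=[\alpha,\beta)$ we write $v_1,v_2$ for its left and right child.

The blocks of $j$ have strictly decreasing sizes from left to right. They are exactly the left children whose sibling contains $j$. In particular, $u$ is a block of at most $|u|$ values of $j$.

The *windows of $i$* are the maximal intervals contained in $\{i,\dots,R-1\}$. They have strictly increasing sizes, and they are exactly the right children whose sibling contains $i-1$. Hence
$$w^j_{i-1}=R/|W|\qquad\text{whenever $j$ lies in the window $W$ of $i$.}\tag{1}$$
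Call $i\in\{1,\dots,R-1\}$ *active* if it has at least $T/2$ windows. The number of windows equals the number of zeros among the $T$ bits of $i-1$, so at least $R/2$ indices are active.

**Expander Graphs.** There is an absolute constant $d$ such that, for every $R$, there is a $d$-regular undirected multigraph $X$ on $R^6$ vertices whose normalized adjacency matrix has all nontrivial eigenvalues in $[-\frac1{10},\frac1{10}]$. A fixed power of the Margulis–Gabber–Galil graph has this property; see [HLW06].

## 4 Large Girth via Tree Codes

In this section we define the graph and show that its cycles are long. Let $R$ be sufficiently large, let $b=R^3$, and let $p$ be a prime in $[2^b,2^{b+1}]$. Let $M=C_0R$, where $C_0\ge2$ is an integer constant chosen in Section 6.

### 4.1 Generators

Let $H_j=\{h\in\mathbb Z_p^R:h_{<j}=0\}$. We choose a vector $g_{j,x}\in H_j$ for each $1\le j<R$ and $x\in X$.

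A *$j$-shift* acts on a pair $(z,h)\in X^R\times\mathbb Z_p^R$. It takes a two-step walk $z_j,x,x'$ in $X$, replaces $z_j$ by $x'$, and adds $g_{j,x}$ to $h$. An *inverse $j$-shift* subtracts $g_{j,x}$ instead. Both operations have *type* $j$.

**Lemma 5 (Generators).** *There are an absolute constant $c_0>0$ and a choice of the vectors $g_{j,x}$ such that:*

*(i) Every nontrivial character $\chi$ of $H_j$ satisfies $|\mathbb E_x\,\chi(g_{j,x})|\le\frac1{10}$.*

*(ii) Consider a sequence of operations of types at least $i$ that contains an $i$-shift, contains no inverse $i$-shift, and returns $h$ to its initial value. For each window $W$ of $i$, more than $c_0b|W|$ of its operations have type at most $\max W$.*

*Proof.* Choose the vectors independently and uniformly. As in the Alon–Roichman theorem [AR94], (i) follows from a union bound. By Hoeffding's inequality a fixed pair $(j,\chi)$ fails with probability $2^{-\Omega(R^6)}$, and there are $2^{O(R^4)}$ pairs.

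For (ii), put $c_0=1/(4\log(4d^2))$, and fix $i$ and $W$. Write $s=|W|$ and $f=\lfloor c_0bs\rfloor$. Only the types from $i$ to $\max W$ affect the coordinates in $W$, and there are fewer than $2s$ such types.

Suppose at most $f$ operations have these types. Their total contribution to $h$ is determined by the initial values $z_j$, the number of operations of each type, and the sign and walk of each operation. The interleaving of different types is irrelevant. So the number of descriptions is at most
$$|X|^{2s}\cdot2^{f+2s}\cdot(2d^2)^f\le2^{bs/2}.$$
In each description some $g_{i,x}$ has a coefficient between $1$ and $f<p$. The contribution therefore vanishes on $W$ with probability $p^{-s}\le2^{-bs}$. A union bound over all descriptions and all pairs $(i,W)$ gives failure probability at most $RT2^{-b/2}$. ∎

### 4.2 The Graph

The vertices of $G$ are the tuples $(z,h,a,\varphi)$ with
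$$z\in X^R,\qquad h\in\mathbb Z_p^R,\qquad a=(a_1,\dots,a_R)\in[2^b]^R,\qquad\varphi\in[RM]^R.$$
We call the $a_j$ *clocks* and $\varphi_0,\dots,\varphi_{R-1}$ *wallets*. One coin of Section 2 is worth $R$ units here; Lemma 13 needs this finer scale. The number $N$ of vertices satisfies $\log N=\Theta(R^4)$.

There are four kinds of edges $(z,h,a,\varphi)\to(z',h',a',\varphi')$. Entries of the head that are not mentioned are arbitrary.

- **Tick.** The entries $z,h,a$ are unchanged, and $\varphi'_k=\min\{\varphi_k+1,RM-1\}$ for all $k$. We omit loops.
- **$j$-reset**, for $1\le j\le R$. The entries $z,h,a_{<j}$ are unchanged, $a'_j=a_j+1$, and $\varphi'_{<j}\le\varphi_{<j}$.
- **$j$-flip**, for active $j$. The pair $(z,h)$ undergoes a $j$-shift, $a_{<j}$ is unchanged, and $\varphi'_{<j}\le(\varphi-Rw^j)_{<j}$.
- **$j$-undo**, for active $j\ge2$. The pair $(z,h)$ undergoes an inverse $j$-shift, $a_{<j-1}$ is unchanged, $a'_{j-1}=a_{j-1}+1$, and $\varphi'_{<j}\le(\varphi-Rw^j)_{<j}$.

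Only ticks count towards length, and only ticks may be cut. We call the other edges *free*.

**Lemma 6 (Girth).** *Every cycle of $G$ contains $\Omega(R^5T)$ ticks.*

*Proof.* Ticks increase $\sum_k\varphi_k$, so the cycle has a free edge. Give $j$-resets and $j$-flips level $j$, and give $j$-undos level $j-1$. Let $i$ be the least level on the cycle.

Ticks and edges of higher level leave $a_i$ unchanged, while resets and undos of level $i$ increase it. So the cycle contains an $i$-flip, and $i$ is active. By the choice of $i$, all flips on the cycle have type at least $i$, and all undos have type greater than $i$. Thus Lemma 5(ii) applies.

For a window $W$ of $i$, let $f_W$ count the flips and undos with type in $W$. No free edge on the cycle increases wallet $i-1$, and a tick increases it by at most one. By (1), the number of ticks is at least $R^2\sum_Wf_W/|W|$. Order the windows from left to right. Their sizes at least double, so
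$$2\sum_W\frac{f_W}{|W|}\ \ge\ \sum_W\frac1{|W|}\sum_{W'\le W}f_{W'}\ \ge\ c_0b\cdot\frac T2.\qquad∎$$

## 5 The Overlap Theorem

In this section we prove Theorem 4; the graph $G$ plays no role here. We define the error terms in Section 5.1, treat a single block in Section 5.2, and combine the blocks in Section 5.3. Throughout, $\theta\in(0,\frac1{20}]$ is a constant that will depend only on $\gamma$.

### 5.1 Walls and Loads

Fix a hierarchy $P$. A *step* $(\psi,k)$ joins $\psi$ to $\psi+e_k$, with addition modulo $M$. For an interval $v=[\alpha,\beta)$ containing $k$, the step is a *$v$-wall* if
$$\psi_k=M-1\qquad\text{or}\qquad P_\beta(\psi)\ne P_\beta(\psi+e_k).$$
This depends only on $\psi_{<\beta}$. A $v$-wall is also a $v'$-wall for every $v'\supseteq v$. A *wall* is an $[R]$-wall, and its *class* is the smallest $v$ for which it is a $v$-wall. Put
$$\delta=\sum_k\Pr[(\psi,k)\text{ is a wall}]=\operatorname{per}(P)+R/M.$$

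We charge walls to points in two ways. First, for $v=[\alpha,\beta)$ let
$$t_v(\psi)=\sum_{k\in v}\Pr_{\psi'}\big[(\psi',k)\text{ is a wall of class }v\ \big|\ \psi'_{<\alpha}=\psi_{<\alpha}\big].$$
Second, the walls divide each line in direction $k$ into paths, which we call *$k$-segments*. There is one $k$-segment for each wall in direction $k$. An *allocation* is a family of functions $q_k:\Omega\to\mathbb R_{\ge0}$ such that $q_k$ sums to 1 on every $k$-segment.

The *load* of $v$ is the function
$$\lambda_v=\sum_{v'\subseteq v}t_{v'}+\sum_{k\in v}q_k.$$
It satisfies $\lambda_v\ge\lambda_{v_1}+\lambda_{v_2}$ and $\mathbb E\lambda_{[R]}=2\delta$. We say that $u$ is *$\theta$-light at $\psi$* if $\lambda_{u'}(\psi)\le\theta|u'|/R$ for every interval $u'\supseteq u$.

**Lemma 7 (Balanced Allocation).** *There is an allocation with the following property. If $k\in u$ and $u$ is $\theta$-light at some point of a $k$-segment, then $u$ is $2\theta$-light at every point of that segment where $q_k>0$.*

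*Proof.* The allocations form a product of simplices. The quantity
$$\operatorname{cost}_k(\psi)=\max_{v\ni k}\big(\lambda_v(\psi)-\theta|v|/R\big)$$
depends continuously on the allocation. Map each allocation to the set of allocations that use only points of minimum $\operatorname{cost}_k$ on every $k$-segment. This correspondence has nonempty convex values and a closed graph. By Kakutani's theorem it has a fixed point, which we take.

If $k\in u$ and $u$ is $\theta$-light at $\psi$, then $\operatorname{cost}_k(\psi)\le\theta|u|/R$. Indeed, the terms with $v\supseteq u$ are at most zero, and the others are at most $\lambda_u(\psi)$. The same bound on $\operatorname{cost}_k$ holds wherever $q_k>0$ on the segment of $\psi$. At such points, $\lambda_{u'}\le\theta(|u'|+|u|)/R\le2\theta|u'|/R$ for all $u'\supseteq u$. ∎

Fix this allocation, and note that it does not depend on $j$. Now let $u_1,\dots,u_m$ be the blocks of some $j$, and write $u_\ell=[\beta_{\ell-1},\beta_\ell)$. We define three error terms.

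- Let $\mathrm{Bad}_j$ be the set of points at which some block of $j$ is not $\theta$-light.
- For an interval $u$, let
$$\sigma_u=\frac R{|u|}\sum_{v\subseteq u}\frac{|v|}{|u|}\Big(t_v+\lambda_v\cdot\mathbb 1[u\text{ is $2\theta$-light and $v$ is not}]\Big).$$
- For $k\in u_\ell$, the *date* of the step $(\psi,k)$ is the least $\ell'\in\{\ell,\dots,m\}$ such that $\psi_k=M-1$ or $P_{\beta_{\ell'}}$ changes along the step. It is $\infty$ if there is no such $\ell'$. The date equals $\ell$ exactly for $u_\ell$-walls. Let
$$x_\ell(\psi)=\frac R{|u_\ell|}\sum_{k\in u_\ell}(3/2)^{\operatorname{date}(\psi,k)-\ell}\cdot\mathbb 1[\ell<\operatorname{date}(\psi,k)<\infty].$$

Finally, put $\mathcal E_j(P)=\Pr[\mathrm{Bad}_j]+\sum_{\ell=1}^m\mathbb E[\sigma_{u_\ell}+x_\ell]$.

**Lemma 8 (Total Error).** $\sum_j\mathcal E_j(P)\le(4/\theta+11)R\delta$.

*Proof.* We bound the three terms separately.

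Fix $\psi$, and consider the maximal intervals $v$ with $\lambda_v>\theta|v|/R$. Their total size is at most $R\lambda_{[R]}/\theta$. If $\psi\in\mathrm{Bad}_j$, then $j$ lies in one of them or in its sibling. Hence $\sum_j\Pr[\mathrm{Bad}_j]\le4R\delta/\theta$.

Next, the $\sigma$-terms at $\psi$ sum to at most $\sum_u|u|\sigma_u$. The terms $t_v$ contribute at most $2R\sum_vt_v\le2R\lambda_{[R]}$ to this sum. If $u$ is $2\theta$-light and $v\subseteq u$ is not, then $v\subseteq v^*\subsetneq u$ for some maximal interval $v^*$ with $\lambda_{v^*}>2\theta|v^*|/R$. So the remaining terms contribute at most
$$R\sum_{v^*}\Big(\sum_{u\supsetneq v^*}\frac{|v^*|}{|u|}\Big)\Big(\sum_{v\subseteq v^*}\frac{|v|}{|v^*|}\lambda_v\Big)\le R\sum_{v^*}2\lambda_{v^*}\le2R\lambda_{[R]}.$$
In expectation, the $\sigma$-terms total at most $8R\delta$.

Finally, consider a step $(\psi,k)$ that contributes to $x_\ell$ for some $j$. It is a wall. Let $i$ be least such that $P_{i+1}$ changes along it. Then $i$ lies in a later block $u'$ of $j$, and hence in the sibling of $u_\ell$. So $u_\ell$ is determined by $k$ and $i$, and does not depend on $j$.

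We have $|u'|=2^{-\nu}|u_\ell|$ for some $\nu\ge\operatorname{date}(\psi,k)-\ell\ge1$. Given $\nu$, the interval $u'\ni i$ is determined, and it is a block of at most $|u'|$ values of $j$. Over all $j$, the step thus contributes at most $R\sum_{\nu\ge1}(3/4)^\nu=3R$. So the $x$-terms total at most $3R\delta$. ∎

For fixed $j$ and $0\le\beta\le j$, let $Z_\beta$ be the set of $\psi$ such that $\Pr[\mathrm{Bad}_j\mid\psi_{<\beta'}]>\frac13$ for some $\beta'\le\beta$. Membership depends only on $\psi_{<\beta}$, and the sets increase with $\beta$. Doob's maximal inequality gives
$$\Pr[Z_j]\le3\Pr[\mathrm{Bad}_j].\tag{2}$$

### 5.2 A Single Block

Fix two hierarchies $P^0,P^1$, an index $j$, and a block $u=[\alpha^*,\beta^*)$ of $j$. Put $w=R/|u|$. Also fix two prefixes $A^0,A^1\in[M]^{\alpha^*}$, which may differ.

In this subsection $\xi$ is a uniformly random assignment to the coordinates $\alpha^*,\dots,R-1$. A superscript $s$ means that a quantity is evaluated for $P^s$ at the point $(A^s,\xi)$. We abbreviate $t_v=t_v^0+t_v^1$ and $Z_\beta=Z_\beta^0\cup Z_\beta^1$.

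For $v=[\alpha,\beta)\subseteq u$, call $\xi$ *$v$-deep* if $\xi_k+w<M$ for all $k\in v$, and $P^s_\beta(\xi+w\mathbf 1_v)=P_\beta^s(\xi)$ for both $s$. By monotonicity, a $v$-deep point is $v'$-deep for all $v'\subseteq v$.

For a function $f$ of $\xi$, define
$$\operatorname{TV}^s_v(f)=\sum_{k\in v}\mathbb E\Big[|f(\xi+e_k)-f(\xi)|\cdot\mathbb 1[(\xi,k)\text{ is not a $v$-wall of }P^s]\Big].$$
Let $\Lambda$ be the set of $\xi$ at which $u$ is $\theta$-light for both hierarchies, and let
$$\hat\lambda_v=\sum_{s}\lambda_v^s\cdot\mathbb 1[u\text{ is $2\theta$-light for }P^s].$$

The first lemma spreads the points that are not deep over their cells.

**Lemma 9 (Spreading).** *For every $v\subseteq u$, every $s\in\{0,1\}$ and every $f\ge0$,*
$$\mathbb E\big[f\cdot\mathbb 1_\Lambda\cdot\mathbb 1[\text{not $v$-deep}]\big]\le4w\operatorname{TV}_v^s(f)+2w\,\mathbb E[f\hat\lambda_v].$$

*Proof.* A *$k$-piece* is a nonempty intersection of a $k$-segment of $P^0$ with a $k$-segment of $P^1$. Place a token on each point of $\Lambda$, and process the coordinates $k\in v$ in turn. In round $k$, each token moves up by $w$ positions among the points of $\Lambda$ in its $k$-piece. If it cannot do so, it is *stuck* and is removed.

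The tokens always occupy distinct points. So in round $k$, at most $w$ tokens cross any given step, and at most $w$ tokens get stuck in any given piece.

A token that starts at $\xi$ and never gets stuck reaches a point $\xi'\ge\xi+w\mathbf 1_v$ without crossing a wall of either hierarchy. By monotonicity, $\xi$ is then $v$-deep. So every token that starts at a point that is not $v$-deep gets stuck.

Compare the value of $f$ at the start of each such token with its value where the token gets stuck. Let $Y$ be the sum of $|f(\xi+e_k)-f(\xi)|$ over all steps with $k\in v$ that are not walls of $P^s$. Then
$$\sum_{\xi\in\Lambda\text{ not $v$-deep}}f(\xi)\ \le\ wY+w\sum_{k\in v}\ \sum_{k\text{-pieces $J$ meeting }\Lambda}\max_Jf.$$

On a $k$-segment of either hierarchy, the maximum of $f$ is at most its $q_k$-weighted average plus its total variation along the segment. Consider a $k$-segment $I$ of $P^s$ that meets $\Lambda$. For its first and last piece, apply this bound to $I$. Every other piece of $I$ is a whole segment of $P^{1-s}$; if it meets $\Lambda$, apply the bound to the piece itself.

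The variation terms add up to at most $3Y$. By Lemma 7, each average only uses points at which $u$ is $2\theta$-light for the corresponding hierarchy. So the averages add up to at most $2\sum_\xi f\hat\lambda_v$. Dividing by the number of points finishes the proof. ∎

Next we build a distribution that is mostly supported on deep points. Given functions $\pi_v$, write $\tilde\pi_v=\pi_{v_1}\pi_{v_2}$, and let $\tilde\pi_v=1$ if $v$ is a singleton.

**Lemma 10 (Deep Density).** *There are functions $\pi_v\ge0$ of $\xi_{<\beta}$, one for each $v=[\alpha,\beta)\subseteq u$, such that $\mathbb E[\pi_v\mid\xi_{<\alpha}]=1$ and:*

*(i) Over any family of disjoint intervals, $\prod_v\pi_v\le\frac32$ and $\sum_v(\pi_v-1)_+\le\frac12$. Moreover, $\pi_v-1\le6w\sum_{v'\subseteq v}t_{v'}$.*

*(ii) At each point, $\pi_v\ge1$ or $\pi_v=0$. In the second case the point is not $v$-deep, and $\pi_{v'}=0$ whenever $v\subseteq v'\subseteq u$.*

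*(iii) $\mathbb E|\pi_v-\tilde\pi_v|\le3w\,\mathbb Et_v$.*

*(iv) If $\pi_u(\xi)>0$ and $\xi$ is not $u$-deep, then $\xi\in Z_{\beta^*}$.*

*Proof.* Let $F_v$ be the event that $\xi$ is deep for all children of $v$ but is not $v$-deep. We first show that
$$\Pr[F_v\mid\xi_{<\alpha}]\le wt_v.\tag{3}$$
If $v$ is a singleton and $F_v$ occurs, then one of the $w$ steps above $\xi$ is a wall of class $v$ for some $P^s$.

For larger $v$, walk from $\xi+w\mathbf 1_{v_2}$ to $\xi+w\mathbf 1_v$, raising the coordinates of $v_1$ in a fixed order. If $F_v$ occurs, this walk crosses a $v$-wall of some $P^s$, because $\xi$ is $v_2$-deep but not $v$-deep. It crosses no $v_1$-wall, because $\xi$ is $v_1$-deep and being a $v_1$-wall does not depend on the coordinates in $v_2$. So it crosses a wall of class $v$.

In both cases the walk has at most $w$ steps per direction. Each step, taken modulo $M$, is uniformly distributed given $\xi_{<\alpha}$. This proves (3).

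List the intervals inside $u$ in preorder. Call $v$ *enabled* if $w\sum_{v'}t_{v'}\le2\theta$, where the sum runs over $v$ and all its predecessors in the list. This depends only on $\xi_{<\alpha}$. Define, from the leaves upwards,
$$\pi_v=\frac{\tilde\pi_v\,(1-\mathbb 1_{F_v})}{1-\mathbb E[\tilde\pi_v\mathbb 1_{F_v}\mid\xi_{<\alpha}]}\quad\text{if $v$ is enabled,}\qquad\pi_v=\tilde\pi_v\quad\text{otherwise.}$$

Let $y_v=3w\sum t_{v'}$, summed over the enabled $v'\subseteq v$. The enabled intervals form an initial part of the list, so $y_u\le6\theta$ and $e^{y_u}\le\frac32$.

We claim that $\pi_v\le e^{y_v}$. By induction $\tilde\pi_v\le e^{y_{v_1}+y_{v_2}}\le\frac32$. By (3), the mass removed at an enabled $v$ is at most $\frac32wt_v\le\frac12$. So the denominator is at least $e^{-3wt_v}$, which proves the claim and with it (i).

Item (ii) is immediate from the definition. Item (iii) holds because $\mathbb E|\pi_v-\tilde\pi_v|$ is twice the expected removed mass.

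For (iv), suppose $\pi_u(\xi)>0$. If every interval is enabled, then no $F_v$ occurs, so $\xi$ is $u$-deep. Otherwise $\sum_{v\subseteq u}t_v^s>\theta|u|/R$ for some $s$. This inequality depends only on $\xi_{<\beta^*}$ and implies $\mathrm{Bad}_j^s$. Hence $\xi\in Z_{\beta^*}$. ∎

The next lemma shows that passing to the density $\pi_u$ barely changes the mean of a function that varies little inside cells. Its proof truncates the function at every interval, in the spirit of the Calderón–Zygmund decomposition [CZ52]. Put
$$\mathrm{err}=\sum_s\big(\Pr[Z^s_{\beta^*}]+\mathbb E\sigma_u^s\big).$$

**Lemma 11 (Small Bias).** *There is an absolute constant $C\ge1$ such that, for both $s$ and every $f:[M]^u\to[-1,1]$,*
$$\big|\mathbb E[\pi_uf]-\mathbb Ef\big|\le C\big(\theta\operatorname{Var}f+w\operatorname{TV}^s_u(f)+\mathrm{err}\big).$$

*Proof.* Let $\mu_v=|v|/|u|$. We define functions $f_v$ of $\xi_{<\beta}$ from the top down, starting with $f_u=f-\mathbb Ef$. Let $\bar f_v$ be $f_v$ clamped to $[-\mu_v,\mu_v]$, and let $r_v=f_v-\bar f_v$. If $v$ has children, let $f_{v_1}$ be the average of $\bar f_v$ over the coordinates in $v_2$, and let $f_{v_2}=\bar f_v-f_{v_1}$. Then $|f_v|\le4\mu_v$, and so $|r_v|\le3\mu_v$.

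**Two budgets.** Pointwise we have $f_v^2\ge\bar f_v^2+2\mu_v|r_v|$. By orthogonality, $\mathbb E\bar f_v^2=\mathbb Ef_{v_1}^2+\mathbb Ef_{v_2}^2$. Summing over the tree gives
$$\sum_{v\subseteq u}2\mu_v\,\mathbb E|r_v|\le\operatorname{Var}f.\tag{4}$$

Both $\bar f_v$ and $r_v$ are non-decreasing functions of $f_v$, so $\operatorname{TV}^s_v(f_v)=\operatorname{TV}^s_v(\bar f_v)+\operatorname{TV}^s_v(r_v)$. Moreover,
$$\operatorname{TV}^s_{v_1}(f_{v_1})+\operatorname{TV}^s_{v_2}(f_{v_2})\le\operatorname{TV}^s_v(\bar f_v)+2\mu_v\,\mathbb Et_v.$$
To see this, note that in the directions of $v_2$ the functions $f_{v_2}$ and $\bar f_v$ have the same increments, and $v_2$-walls coincide with $v$-walls. In the directions of $v_1$, the increments of $f_{v_1}$ are averages of increments of $\bar f_v$. The only newly counted steps are the walls of class $v$, and each contributes at most $2\mu_v$. Summing over the tree gives
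$$w\sum_{v\subseteq u}\operatorname{TV}_v^s(r_v)\le w\operatorname{TV}_u^s(f)+2\,\mathrm{err}.\tag{5}$$

**Expanding the bias.** Define $\rho_u=1$, $\rho_{v_1}=\rho_v$ and $\rho_{v_2}=\rho_v\pi_{v_1}$. Then $\rho_v$ depends only on $\xi_{<\alpha}$, and $\rho_v\le\frac32$ by Lemma 10(i). We have $\tilde\pi_v-1=(\pi_{v_1}-1)+\pi_{v_1}(\pi_{v_2}-1)$, and $\pi_{v_2}-1$ averages to zero over the coordinates in $v_2$. Hence
$$\mathbb E[\rho_v(\tilde\pi_v-1)\bar f_v]=\mathbb E[\rho_{v_1}(\pi_{v_1}-1)f_{v_1}]+\mathbb E[\rho_{v_2}(\pi_{v_2}-1)f_{v_2}].$$
For singletons the left side is zero. Unrolling the recursion gives
$$\mathbb E[\pi_uf]-\mathbb Ef=\sum_{v\subseteq u}\mathbb E[\rho_v(\pi_v-\tilde\pi_v)\bar f_v]+\sum_{v\subseteq u}\mathbb E[\rho_v(\pi_v-1)r_v].$$
By Lemma 10(iii), the first sum has absolute value at most $\frac92w\sum_v\mu_v\mathbb Et_v\le\frac92\,\mathrm{err}$. In the second sum, we split the term of $v=[\alpha,\beta)$ according to whether $\xi\in Z_\beta$.

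**Inside $Z_\beta$.** Fix $\xi$ and consider all intervals of one size. By Lemma 10(ii), at most one of them has $\rho_v>0$ and $\pi_v=0$, because $\rho$ vanishes for all intervals to its right. With Lemma 10(i) this gives $\sum_v\rho_v|\pi_v-1|\le3$ for each size. We have $|r_v|\le3\mu_v$, the values $\mu_v$ halve from one size to the next, and $Z_\beta\subseteq Z_{\beta^*}$. So the total contribution is at most $18\Pr[Z_{\beta^*}]\le18\,\mathrm{err}$.

**Outside $Z_\beta$.** Here $\Pr[\Lambda\mid\xi_{<\beta}]\ge\frac13$, since the complement of $\Lambda$ lies in $\mathrm{Bad}_j^0\cup\mathrm{Bad}_j^1$. The integrand depends only on $\xi_{<\beta}$, so the contribution of $v$ is at most $\frac92\mathbb E[|\pi_v-1|\,|r_v|\,\mathbb 1_\Lambda]$.

On $\Lambda$, Lemma 10 gives $|\pi_v-1|\le\mathbb 1[\text{not $v$-deep}]+6w\hat\lambda_v$. Applying Lemma 9 to $|r_v|$ bounds the contribution of $v$ by
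$$18w\operatorname{TV}_v^s(r_v)+36w\,\mathbb E[|r_v|\hat\lambda_v].$$
The first terms are summed by (5). For the second terms, treat the two hierarchies separately. Where $v$ is $2\theta$-light, $w$ times its load is at most $2\theta\mu_v$. Elsewhere, the bound $|r_v|\le3\mu_v$ produces a term of $\sigma_u$. Therefore, by (4),
$$w\sum_v\mathbb E[|r_v|\hat\lambda_v]\le4\theta\sum_v\mu_v\mathbb E|r_v|+3\,\mathrm{err}\le2\theta\operatorname{Var}f+3\,\mathrm{err}.\qquad∎$$

### 5.3 Combining the Blocks

Multiplying the densities of all blocks could give a density as large as $(3/2)^m$, which would magnify the errors. We therefore keep a separate prefix $A^s$ for each hierarchy, evaluate the errors there, and connect $A^s$ to the safe point by walks.

*Proof of Theorem 4.* Choose $\theta\le\frac1{20}$ such that $\kappa:=C\theta\le\min\{\frac18,\frac\gamma2\}$. Let $C'=4C+3$ and
$$\varepsilon_j(P)=3(C'+1)\,\mathcal E_j(P).$$
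The first claim is Lemma 8. For the second, fix $j$ with blocks $u_1,\dots,u_m$. An *$\ell$-prefix* is an element of $[M]^{\beta_\ell}$.

**Values.** Let $\Psi(f)=\mathbb Ef-\kappa\operatorname{Var}f$. This functional is monotone on functions with values in $[-1,1]$, because its gradient $1-2\kappa(f-\mathbb Ef)$ is nonnegative.

For each hierarchy we define functions $V_\ell$ on $\ell$-prefixes; we omit the superscript $s$ for now. Let $V_m=1$ on $U\setminus Z_j$ and $V_m=-1$ elsewhere. For an $(\ell-1)$-prefix $A$, put
$$\Delta_\ell(A)=C'\,\mathbb E\big[\mathbb 1_{Z_{\beta_\ell}\setminus Z_{\beta_{\ell-1}}}+\sigma_{u_\ell}+x_\ell\ \big|\ A\big],$$
$$V_{\ell-1}(A)=\max\big\{-1,\ \Psi(V_\ell(A,\cdot))-\Delta_\ell(A)\big\}.$$
All values lie in $[-1,1]$, and $V_\ell=-1$ on $Z_{\beta_\ell}$.

The function $\omega(x)=x-2\kappa x^2$ has slope in $[0,2]$ on $[-1,1]$. Hence
$$\omega(V_{\ell-1}(A))\ge\omega\big(\mathbb EV_\ell(A,\cdot)\big)-2\kappa\operatorname{Var}V_\ell(A,\cdot)-2\Delta_\ell(A)=\mathbb E\,\omega(V_\ell(A,\cdot))-2\Delta_\ell(A).$$
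Iterating this and using (2), we obtain
$$V_0\ge\omega(V_0)\ge\mathbb EV_m-2\kappa-2\sum_\ell\mathbb E\Delta_\ell\ge2\Pr[U]-1-\gamma-2\varepsilon_j(P).$$
So the hypothesis of the theorem gives $V_0^0+V_0^1>0$.

**Risks.** For a step $(\psi,k)$ between two $\ell$-prefixes, define
$$\operatorname{risk}_\ell(\psi,k)=2\,\mathbb E\big[(3/2)^{(\operatorname{date}-\ell)_+}\cdot\mathbb 1[\operatorname{date}<\infty]\big],$$
where the expectation is over the later coordinates. Risks have the following property.

$(\ast)$ If a step between $(\ell-1)$-prefixes is extended by drawing the coordinates in $u_\ell$ from a probability density bounded by $\frac32$, then the expectation of its $\operatorname{risk}_\ell$ is at most its $\operatorname{risk}_{\ell-1}$.

Indeed, if the date is at most $\ell-1$, then both risks equal 2. Otherwise the uniform average of $\operatorname{risk}_\ell$ is $\frac23\operatorname{risk}_{\ell-1}$.

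**The invariant.** For $\ell=0,\dots,m$ we construct $\ell$-prefixes $A^0,A^1,B$ such that $B^+:=B+w^j_{<\beta_\ell}$ also lies in $[M]^{\beta_\ell}$. For each $s$ we also construct a walk from $A^s$ to $B$ and a walk from $A^s$ to $B^+$. Walks may traverse steps in either direction, and their risks are measured in $P^s$. We maintain that
$$V_\ell^0(A^0)+V_\ell^1(A^1)>\text{the total $\operatorname{risk}_\ell$ of the four walks}.\tag{6}$$
For $\ell=0$ the prefixes and walks are empty, and (6) holds.

**The inductive step.** Suppose (6) holds for $\ell-1$, with total risk $K$. Both values then exceed $-1$. So $A^s\notin Z^s_{\beta_{\ell-1}}$, and
$$V^s_{\ell-1}(A^s)=\Psi(V_\ell^s(A^s,\cdot))-\Delta^s_\ell(A^s).$$

Apply Section 5.2 to $u=u_\ell$ and the prefixes $A^0,A^1$. Put $\bar x^s=\mathbb E[x_\ell^s\mid A^s]$. By the definitions,
$$w\sum_{k\in u}\mathbb E\big[\operatorname{risk}_\ell^s(\xi,k)\cdot\mathbb 1[(\xi,k)\text{ is not a $u$-wall of }P^s]\big]=2\bar x^s.\tag{7}$$

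For $\xi,\xi'\in[M]^u$, let $\operatorname{dist}^s(\xi',\xi)$ be the least total $\operatorname{risk}_\ell$ of a walk from $(A^s,\xi')$ to $(A^s,\xi)$ that uses only directions in $u$ and no $u$-wall of $P^s$. It is $\infty$ if there is no such walk. Define
$$f^s(\xi)=\max_{\xi'}\big(V^s_\ell(A^s,\xi')-2\operatorname{dist}^s(\xi',\xi)\big).$$
Then $V_\ell^s(A^s,\cdot)\le f^s\le1$. Along a step that is not a $u$-wall, $f^s$ changes by at most twice the risk of the step. By (7), $w\operatorname{TV}^s_u(f^s)\le4\bar x^s$. Lemma 11 and the monotonicity of $\Psi$ now give
$$\mathbb E[\pi_uf^s]\ge\Psi(V_\ell^s(A^s,\cdot))-4C\bar x^s-C\,\mathrm{err}.$$

We account for two further costs.

- For $u$-deep $\xi$, consider the walks from $(A^s,\xi)$ to $(A^s,\xi+w\mathbf 1_u)$ that raise the coordinates in a fixed order. Let $\operatorname{up}(\xi)$ be their total $\operatorname{risk}_\ell$, and let $\operatorname{up}(\xi)=0$ for other $\xi$. These walks cross no $u$-wall. By (7) and $\pi_u\le\frac32$, we have $\mathbb E[\pi_u\operatorname{up}]\le3(\bar x^0+\bar x^1)$.
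- Append $\xi$ to every point of the old walks to $B$, and append $\xi+w\mathbf 1_u\bmod M$ to every point of the old walks to $B^+$. Let $\operatorname{old}(\xi)$ be the total $\operatorname{risk}_\ell$ of the resulting walks. By $(\ast)$, we have $\mathbb E[\pi_u\operatorname{old}]\le K$.

Let $\Gamma=f^0+f^1-\operatorname{up}-\operatorname{old}$, so that $\Gamma\le2$. By Lemma 10(iv), the points that are not $u$-deep have $\pi_u$-mass at most $\frac32\,\mathrm{err}$. Therefore
$$\begin{aligned}\mathbb E\big[\pi_u\Gamma\cdot\mathbb 1[u\text{-deep}]\big]&\ge\sum_s\Psi(V^s_\ell(A^s,\cdot))-C'(\bar x^0+\bar x^1+\mathrm{err})-K\\&=V_{\ell-1}^0(A^0)+V_{\ell-1}^1(A^1)-K>0.\end{aligned}$$

Choose a $u$-deep $\xi$ with $\Gamma(\xi)>0$, and let $\xi^s$ attain the maximum in $f^s(\xi)$. The new prefixes are $(A^0,\xi^0)$, $(A^1,\xi^1)$ and $(B,\xi)$.

Both new walks for $P^s$ begin with a cheapest walk from $(A^s,\xi^s)$ to $(A^s,\xi)$. The first then follows the extended old walk to $(B,\xi)$. The second goes up to $(A^s,\xi+w\mathbf 1_u)$ and follows the extended old walk to $(B^+,\xi+w\mathbf 1_u)$. The two sides of (6) now differ by exactly $\Gamma(\xi)>0$.

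**Conclusion.** For $\ell=m$, inequality (6) forces $V_m^0(A^0)=V_m^1(A^1)=1$, so $A^s\in U^s$. The total risk is less than 2, whereas a step of finite date has $\operatorname{risk}_m=2$. Hence $P_j^s$ is constant along both of its walks, and
$$P_j^s(A^s)=P_j^s(B)=P_j^s(B^+)\qquad\text{for both }s.$$
Any extension of $B$ to a point of $\Omega$ therefore lies in $U^0\cap U^1$ and is $j$-safe for both hierarchies. ∎

## 6 Large Feedback Sets via Entropy

We return to the graph $G$ of Section 4. Fix $\gamma=\frac1{32}$ and an integer $C_0\ge\max\{2,128C_\gamma\}$. In this section we prove the following lemma and then derive the main theorems.

**Lemma 12 (Cut Size).** *Every set $S$ of ticks that meets all cycles of $G$ has size $\Omega(N/R)$.*

Fix such a set and put $\eta=|S|/N$. Number the vertices by distinct integers that increase along every edge of $G\setminus S$. In particular, they increase along all free edges.

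### 6.1 From the Order to Hierarchies

Write the wallets as $\varphi=R\psi+r$, with $\psi\in\Omega$ and $r\in[R]^R$. A *configuration* is a tuple $y=(z,h,a,r)$, so that a vertex is a pair $(y,\psi)$. A *$j$-orbit* is the set of all configurations with prescribed values of $h_{<j}$, $a_{<j}$, $r$ and $(z_i)_{i\ne j}$.

**Thresholds.** We define sets $\emptyset=Q_0\subseteq Q_1\subseteq\dots\subseteq Q_R$ of half-integers, where $Q_j$ depends only on $(h_{<j},a_{<j})$. Each such set divides the vertex numbers into *gaps*.

To obtain $Q_j$ from $Q_{j-1}$, consider every $j$-orbit $O$ with the given $(h_{<j},a_{<j})$ and every gap $K$ of $Q_{j-1}$. Add a threshold that splits the vertices of $O\times\Omega$ with numbers in $K$ into a lower and an upper half, whose sizes differ by at most one. There are at most $R^{7R}$ such orbits, so $|Q_j|\le2^{O(R^2\log R)}$.

**Calm configurations.** A *$j$-fiber* is the set of all vertices with prescribed $z,h,a_{\le j},\varphi_{<j}$. Its *successor* is obtained by increasing $a_j$ by one.

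Call $(z,h,a)$ *calm* if, for every $1\le j\le R$ and every $\varphi_{<j}$, the corresponding $j$-fiber has a successor and the two together lie in a single gap of $Q_j$. A configuration is calm if its triple $(z,h,a)$ is calm.

Every vertex of a $j$-fiber has a $j$-reset to every vertex of the successor. So as $a_j$ grows, the fibers appear one after another in the order, while $Q_j$ stays the same. With everything else fixed, each threshold thus spoils at most two values of $a_j$. The fraction of triples that are not calm is therefore at most
$$R\cdot\big(1+2^{O(R^2\log R)}(RM)^R\big)\big/2^b=o(1).$$

For calm $(z,h,a)$, let $\hat P_j(\varphi)$ be the number of thresholds of $Q_j$ below the vertex $(z,h,a,\varphi)$. For calm $y$, put $P_j^y(\psi)=\hat P_j(R\psi+r)$.

**Lemma 13 (Perimeter).** *For calm $y$, the sequence $P^y$ is a hierarchy. Moreover,*
$$\mathbb E_y\big[\mathbb 1[y\text{ calm}]\cdot\operatorname{per}(P^y)\big]\le2R\eta.$$

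*Proof.* Fix a calm triple. By calmness, $\hat P_j$ depends only on $\varphi_{<j}$. It determines $\hat P_{j-1}$ because $Q_{j-1}\subseteq Q_j$. If $\varphi'\le\varphi$, there is a $j$-reset from the fiber of $\varphi_{<j}$ to the successor of the fiber of $\varphi'_{<j}$. Hence $\hat P_j(\varphi)\le\hat P_j(\varphi')$, and $P^y$ is a hierarchy.

Let $\eta'$ be the fraction of $\varphi$ whose outgoing tick is in $S$. Write $\oplus$ for addition capped at $RM-1$, and for $0\le k\le R$ let
$$J_k=\{\varphi:\hat P_R(\varphi)=\hat P_R(\varphi\oplus\mathbf 1_{[k]})\}.$$
These sets decrease with $k$. Along a tick outside $S$ the vertex number increases, while $\hat P_R$ cannot increase. So $\hat P_R$ is constant along such a tick, and $\Pr[\varphi\notin J_R]\le\eta'$.

If $\varphi\in J_{k+1}$ and $\varphi_k<RM-1$, then $\varphi+e_k$ has the same label as $\varphi$ and lies in $J_k$. Consequently, if $\varphi\in J_k$ and $\varphi+Re_k$ have different labels, then one of $\varphi,\dots,\varphi+(R-1)e_k$ lies in $J_k\setminus J_{k+1}$. Averaging over $r$ gives
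$$\mathbb E_r\operatorname{per}(P^y)\le\sum_{k\in[R]}\big(\eta'+R\Pr[J_k\setminus J_{k+1}]\big)\le2R\eta'.$$
Now average over the triples. ∎

Put $\varepsilon_j(y)=\varepsilon_j(P^y)$ for calm $y$, and $\varepsilon_j(y)=1$ otherwise. Theorem 4 and Lemma 13 give
$$\sum_j\mathbb E_y\,\varepsilon_j(y)\le C_\gamma R\,(2R\eta+1/C_0)+o(R).\tag{8}$$

### 6.2 Each Active Type Adds Entropy

Let $\mathrm H$ denote Shannon entropy with respect to a uniform $\psi\in\Omega$.

**Lemma 14 (Entropy Gain).** *For every active $j$,*
$$\mathbb E_y\big[\mathbb 1[y\text{ calm}]\cdot\mathrm H(P_j^y\mid P_{j-1}^y)\big]\ge1-8\gamma-16\,\mathbb E_y\varepsilon_j(y)-o(1),$$
*where the $o(1)$ term is uniform in $j$.*

*Proof.* Fix a $j$-orbit $O$. The sets $Q_{j-1}$ and $Q_j$ are the same throughout $O$. For $y\in O$ and a gap $K$ of $Q_{j-1}$, let $\mu_y(K^-)$ and $\mu_y(K^+)$ be the fractions of $\psi$ for which $(y,\psi)$ lies in the lower and the upper half of $K$. Let $\bar\mu$ and $\bar\varepsilon$ be the averages of $\mu_y$ and $\varepsilon_j(y)$ over $O$.

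Draw $y\in O$ uniformly. Obtain $y'$ by applying a uniformly random $j$-shift and redrawing $a_{\ge j}$. Then $y'$ is also uniform in $O$.

**Neighbors have similar distributions.** Suppose that $y$ and $y'$ are calm and that $\psi$ is $j$-safe for both hierarchies. There is a $j$-flip from $(y,\psi+w^j)$ to $(y',\psi)$, so
$$P_j^y(\psi)=P_j^y(\psi+w^j)\le P_j^{y'}(\psi).$$
If $j\ge2$, there is also a $j$-undo from $(y',\psi+w^j)$ into the successor of the $(j-1)$-fiber of $(y,\psi)$. Since $y$ is calm,
$$P^{y'}_{j-1}(\psi)=P_{j-1}^{y'}(\psi+w^j)\le P_{j-1}^y(\psi).$$
For $j=1$ this inequality is trivial. Thus $(y,\psi)$ and $(y',\psi)$ lie in the same gap of $Q_{j-1}$. Moreover, if the first lies in the upper half, then so does the second.

Let $\mathcal K$ be any set of gaps. Let $U^0$ consist of the $\psi$ for which $(y,\psi)$ lies in the upper half of a gap in $\mathcal K$. Let $U^1$ consist of the $\psi$ for which $(y',\psi)$ does not. No point of $U^0\cap U^1$ is $j$-safe for both hierarchies. So Theorem 4 gives
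$$\sum_{K\in\mathcal K}\big(\mu_y(K^+)-\mu_{y'}(K^+)\big)\le\gamma+\varepsilon_j(y)+\varepsilon_j(y').$$
In the same way, $\sum_{K\in\mathcal K}(\mu_{y'}(K^-)-\mu_y(K^-))$ obeys this bound. Both bounds hold trivially if $y$ or $y'$ is not calm.

Each entry of $\mu_y-\mu_{y'}$ has mean zero, so its positive and negative parts have equal means. It follows that
$$\mathbb E\|\mu_y-\mu_{y'}\|_1\le4(\gamma+2\bar\varepsilon).\tag{9}$$

**The orbit expands.** We claim that the transition operator of $y\mapsto y'$ has norm at most $\frac12$ on functions of mean zero. The operator averages out the clocks. For a character $\chi$ of $H_j$, it acts on functions of the form $f(z_j)\chi(h_{\ge j})$ as $AD_\chi A$. Here $A$ is the normalized adjacency matrix of $X$, and $D_\chi=\operatorname{diag}(\chi(g_{j,x}))$.

For trivial $\chi$, the norm on functions of mean zero is at most $\frac1{100}$. For nontrivial $\chi$, write $A=\Pi+E$, where $\Pi$ projects onto the constants and $\|E\|\le\frac1{10}$. By Lemma 5(i),
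$$\|AD_\chi A\|\le\|\Pi D_\chi\Pi\|+2\|E\|\le\tfrac3{10}.$$
This proves the claim.

Let $y''\in O$ be uniform and independent of $y$. For an indicator function $f$, the claim gives
$$\mathbb E|f(y)-f(y')|\ge\operatorname{Var}f=\tfrac12\,\mathbb E|f(y)-f(y'')|.$$
Integrating over level sets extends the inequality between the outer terms to all real $f$. Apply it to each entry of $\mu_y$. By (9) and convexity, $\mathbb E\|\mu_y-\bar\mu\|_1\le8(\gamma+2\bar\varepsilon)$.

**The halves are balanced.** By the choice of thresholds,
$$\sum_K|\bar\mu(K^+)-\bar\mu(K^-)|\le(|Q_{j-1}|+1)/2^b=o(1).$$
The binary entropy of $x$ is at least $1-|2x-1|$. So for calm $y$,
$$\mathrm H(P_j^y\mid P_{j-1}^y)\ge1-\sum_K|\mu_y(K^+)-\mu_y(K^-)|\ge1-\|\mu_y-\bar\mu\|_1-o(1).$$
Average over $y$ and over all orbits. The configurations that are not calm cost another $o(1)$. ∎

*Proof of Lemma 12.* Every hierarchy satisfies
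$$\mathrm H(P_R)\le\sum_k\mathrm H\big(P_R\mid(\psi_i)_{i\ne k}\big)\le M\operatorname{per}(P).$$
The first inequality follows from the chain rule and the independence of the coordinates. The second holds because a line with $x$ label changes has entropy at most $\log(1+x)\le x$. By Lemma 13,
$$\mathbb E_y\big[\mathbb 1[y\text{ calm}]\cdot\mathrm H(P_R^y)\big]\le2C_0R^2\eta.$$

On the other hand, $\mathrm H(P_R)=\sum_j\mathrm H(P_j\mid P_{j-1})$. Sum Lemma 14 over $R/2$ active indices and use (8). This bounds the same expectation from below by
$$\frac R2(1-8\gamma)-16C_\gamma R\Big(2R\eta+\frac1{C_0}\Big)-o(R)\ \ge\ \frac R4-32C_\gamma R^2\eta-o(R).$$
Comparing the two bounds gives $\eta=\Omega(1/R)$. ∎

### 6.3 Proofs of the Main Theorems

*Proof of Theorem 2.* Define a directed graph $G'$ whose vertices are the ticks of $G$. Join $e$ to $e'$ if the head of $e$ reaches the tail of $e'$ by a possibly empty path of free edges. Then $G'$ has at most $N$ vertices.

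A cycle of $G'$ yields a closed walk of $G$ with the same number of ticks. By Lemma 6, $G'$ has girth $g=\Omega(R^5T)$. Conversely, every cycle of $G$ contains ticks, and these form a cycle of $G'$. By Lemma 12, $\tau(G')=\Omega(N/R)$. In particular, $g$ is finite.

Given $n$, choose the largest $T$ with $N\le n$. Then $R^4=\Theta(\log n)$ and $T=\Theta(\log\log n)$. Take $\lfloor n/N\rfloor$ disjoint copies of $G'$, and add isolated vertices to reach $n$ vertices. The result has girth $g$ and $\tau=\Omega(n/R)$. Hence
$$\tau\cdot g=\Omega(nR^4T)=\Omega(n\log n\log\log n).\qquad∎$$

*Proof of Theorem 1.* Take the graph of Theorem 2 on $n_0=\lfloor\sqrt n\rfloor-1$ vertices, with girth $g$ and feedback vertex number $\tau$. Replace each vertex by a directed path with $n_0$ edges. Replace each edge $xy$ by an edge from the end of the path of $x$ to the start of the path of $y$. Add isolated vertices to reach $n$ vertices.

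The new graph has at most $2n_0^2$ edges and girth at least $gn_0$. Every feedback arc set has at least $\tau$ edges, since mapping each of its edges to the path that contains its tail gives a feedback vertex set of the old graph.

Let $D=gn_0/3$. Two distinct vertices cannot be within distance $D$ of each other in both directions. So every outcome $S$ of an LDD is a feedback arc set, and
$$\tau\le\mathbb E|S|\le2n_0^2\cdot L/D.$$
This gives $L\ge\tau g/(6n_0)=\Omega(\log n\log\log n)$.

Finally, weight $1/(gn_0)$ on every edge is a fractional feedback arc set of value at most $2n_0/g$. So the same graph has integrality gap $\Omega(\log n\log\log n)$ for Feedback Arc Set. ∎

*Proof of Corollary 3.* Take the graph of Theorem 2 with $n=k-1$, and let $g$ be its girth. The disjoint union of $g$ copies has $\tau^*\le g\cdot n/g<k$ and $\tau=\Omega(k\log k\log\log k)$. ∎
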